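\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Large packets of Brownian paths]{Intersection exponents for large packets of 3-dimensional Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $k$ red and $l$ blue Brownian paths in $\R^3$, and the exponent $\xi(k,l)$ for the probability that the two colours do not meet. When $k$ and $l$ are of the same order, we show that $\xi(k,l)$ equals the explicit cost of confining the colours to complementary circular cones, less a term of exact order $k^{2/3}$. In particular, $2k-\xi(k,k)\asymp k^{2/3}$. With more colours, the large-packet limit is a spectral partition problem on the sphere, and the exponent for $m$ mutually avoiding paths has order $m^{3/2}$. We also prove the conjecture of Lawler and Vermesi that two paths are most likely to avoid each other when they start at antipodal points.
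\end{abstract}

\maketitle

\section{Introduction}

Let $k$ red and $l$ blue independent Brownian motions in $\R^3$ start at uniform points of the unit sphere, and stop each of them at distance $e^n$ from the origin. The probability that no red path meets a blue path is $e^{-n\xi(k,l)+o(n)}$, where $\xi(k,l)$ is the \emph{intersection exponent} (Burdzy and Lawler, 1990). These numbers control the fine geometry of the Brownian path. For example, its cut points have dimension $2-\xi(1,1)$ (Lawler, 1996).

The qualitative theory is well developed. Lawler and Vermesi (2012) proved that a pair of paths conditioned not to intersect approaches an invariant measure exponentially fast. As a function of a real second argument, $\xi$ is strictly concave (Lawler, 1998) and analytic (Gao et al., 2024). Much less is known about its values. One has $\xi(1,2)=1$ (Lawler, 1989) and $1/2<\xi(1,1)<0.9999$ (Lawler, 1998; Liu, 2026). For recent simulations, see Shi et al.\ (2026).

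In the plane, the exponents were computed by Lawler, Schramm and Werner (2001, 2002). Their formula gives
\[ \xi_{\rm plane}(k,k)=2k-\tfrac16\sqrt{24k+1}+\tfrac1{12}. \]
The leading term for large planar packets had been found by Werner (1997), and that is the earlier result closest to ours. In the plane, a single path acts as a wall for the other colour. In space a path separates nothing, so two packets are free to interlace.

In this paper we determine the three-dimensional exponents for large packets of comparable size, together with the exact order of the first correction. The leading term is the cost of keeping the colours in complementary circular cones. To see where the correction comes from, let the cones overlap in a band of angular width $\delta$. This lowers the exponent by order $k\delta$, but each of the $kl$ red--blue pairs now meets at rate $\delta^4$ per scale. The two effects balance at $\delta\asymp k^{-1/3}$, for a gain of order $k^{2/3}$. The main work is to show that no arrangement of the paths, however irregular, gains more.

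The same method treats any number of colours. A separate argument settles a conjecture made by Lawler and Vermesi (2012, Section 2.2). We do not improve the bounds on $\xi(1,1)$, and we do not identify the coefficient of $k^{2/3}$. Section \ref{futsec} describes what is left open.

\section{Main result}

\subsection{Preliminaries}

The letters $c,C$ denote positive finite constants that may change from line to line. We write $f\asymp g$ if $cg\le f\le Cg$.

Write a nonzero point of $\R^3$ as $e^t\omega$, and call $t\in\R$ its \emph{level} and $\omega\in S^2$ its \emph{direction}. With the clock $\int|W_s|^{-2}ds$, a Brownian motion $W$ becomes the diffusion on $\R\times S^2$ with generator $\LL/2$, where
\[ \LL=\partial_t^2+\partial_t+\Delta \]
and $\Delta$ is the Laplacian of $S^2$. The solutions of $\LL u=0$ are the usual harmonic functions. Except in Section \ref{refsec}, a \emph{path} means this diffusion, time is measured by this clock, and $B(z,r)$ is a ball in the product metric. We write $T_n$ for the hitting time of level $n$, $D(\omega,r)$ for a geodesic disc in $S^2$, and $|\cdot|$ for area on $S^2$.

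For a nonempty open $\Omega\subset S^2$, let $\lambda(\Omega)$ be the bottom of the Dirichlet spectrum of $-\Delta$. For a bounded function $U\ge0$ on $S^2$, let $\lambda(U)$ be the lowest eigenvalue of $-\Delta+U$. In both cases define $\alpha\ge0$ by
\[ \alpha(\alpha+1)=\lambda. \]
Let $\alpha_\theta$ be the value for a cap of angular radius $\theta$. It is the first positive zero of the Legendre function $\nu\mapsto P_\nu(\cos\theta)$, and $\alpha_{\pi/2}=1$. Let $\bar\alpha(s)$ be the value for a cap of area $s$, with $\bar\alpha(4\pi)=0$.

The following facts are classical, and we use them without proof.

\begin{lemma}[Local estimates]\label{local}
Let $0<\tau\le1/10$. The values on $\overline B(z,3\tau)$ of a positive harmonic function on $B(z,4\tau)$ have bounded ratios. Two independent paths started in $\overline B(z,2\tau)$ meet before leaving $B(z,3\tau)$ with probability at least $c$. The expected exit time from $B(z,4\tau)$ is at most $C\tau^2$. All the constants are absolute.
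\end{lemma}

\begin{lemma}[Caps]\label{caps}
The function $\theta\mapsto\alpha_\theta$ is smooth on $(0,\pi)$, its derivative is strictly negative, and $\alpha_\theta\asymp1/\theta$ as $\theta\to0$.
\end{lemma}

\begin{lemma}[Sperner, 1973; Friedland and Hayman, 1976]\label{FH}
For every nonempty open $\Omega\subset S^2$ we have $\alpha(\Omega)\ge\bar\alpha(|\Omega|)$. Moreover, $\alpha_\theta+\alpha_{\pi-\theta}\ge2$ for all $\theta\in(0,\pi)$.
\end{lemma}

\subsection{Intersection exponents}

Let $m\ge2$. For $1\le i\le m$, take $k_i\ge1$ paths of colour $i$. All paths are independent, start at level $0$ with uniform direction, and are stopped at level $n$. Let $A_n$ be the event that no two paths of different colours meet. The strong Markov property and the Harnack inequality show that $\Prob(A_{n+n'+1})$ is at most a constant times $\Prob(A_n)\Prob(A_{n'})$. Hence the limit
\[ \xi(k_1,\dots,k_m)=-\lim_{n\to\infty}\frac1n\log\Prob(A_n) \]
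exists.

Suppose $\Omega\subset S^2$ is a smooth domain with positive principal eigenfunction $\varphi$. Then $h=e^{\alpha(\Omega)t}\varphi(\omega)$ is harmonic in the cone $\R\times\Omega$. Let $\widehat\Prob^x$ be the law of the corresponding $h$-process started at $x=(0,\omega)$. Comparing the laws of paths stopped at $T_n$, we have
\begin{equation}\label{htrans}
\Prob^x\ \ge\ \frac{\varphi(\omega)}{\max\varphi}\,e^{-\alpha(\Omega)n}\;\widehat\Prob^x .
\end{equation}
We may confine the colours to disjoint cones, and approximate open sets from inside by smooth domains. This gives
\begin{equation}\label{cones}
\xi(k_1,\dots,k_m)\le\Lambda(k_1,\dots,k_m):=\inf\sum_{i=1}^m k_i\,\alpha(\Omega_i),
\end{equation}
where the infimum is over disjoint nonempty open sets $\Omega_1,\dots,\Omega_m\subset S^2$. We use the same definition of $\Lambda$ for positive real arguments. By Lemma \ref{FH},
\[ \Lambda(k,l)=\min_{0<\theta<\pi}\,[\,k\alpha_\theta+l\alpha_{\pi-\theta}\,],\qquad \Lambda(k,k)=2k. \]

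\subsection{Results}

\begin{theorem}\label{main1}
For each $R\ge1$ there exist $0<c<C<\infty$ such that, for all positive integers $k,l$ with $1/R\le l/k\le R$,
\[ \Lambda(k,l)-Ck^{2/3}\ \le\ \xi(k,l)\ \le\ \Lambda(k,l)-ck^{2/3}. \]
In particular, $2k-\xi(k,k)\asymp k^{2/3}$.
\end{theorem}

\begin{theorem}\label{main2}
{\rm (a)} For all $m\ge2$ and $a_1,\dots,a_m>0$,
\[ \lim_{k\to\infty}\frac{\xi(\lceil a_1k\rceil,\dots,\lceil a_mk\rceil)}{k}=\Lambda(a_1,\dots,a_m). \]
{\rm (b)} With $m$ colours and $k$ paths of each colour, $\xi(k,\dots,k)\asymp k\,m^{3/2}$, uniformly in $k\ge1$ and $m\ge2$.
\end{theorem}

The power $3/2$ in (b) is the one suggested by the blob picture of star polymers (Daoud and Cotton, 1982).

For points $x_1,x_2$ of the unit sphere, let $q_n(x_1,x_2)$ be the probability that independent paths from $x_1$ and $x_2$, stopped at level $n>0$, are disjoint. Lawler and Vermesi conjectured the last assertion of the next theorem.

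\begin{theorem}\label{main3}
The probability $q_n(x_1,x_2)$ is a nondecreasing function of the distance between $x_1$ and $x_2$. In particular, it is largest when $x_2=-x_1$.
\end{theorem}

In Section \ref{redsec} we bound $\Prob(A_n)$ by a sum over colourings of the sphere. Theorem \ref{main1} is proved in Section \ref{twosec}, Theorem \ref{main2} in Section \ref{manysec}, and Theorem \ref{main3} in Section \ref{refsec}.

\section{Reduction to colourings}\label{redsec}

\subsection{Colouring lemma}

All constants in this subsection are absolute. Subdivide the faces of a cube dyadically and project radially onto $S^2$. For each $r\in\{1,\frac12,\frac14,\dots\}$ this divides the sphere into $6r^{-2}$ sets, which we call \emph{$r$-squares}. Each has diameter at most $Cr$, contains a disc of radius $cr$, and is the union of four $(r/2)$-squares.

Fix such a scale $w$, and put $\tau=\epsilon_0w$. We choose the constant $\epsilon_0\le1/10$ so small that each $w$-square $q$ contains ten disjoint discs $D(\omega_{q,j},4\tau)$, indexed by $j$ modulo $10$. A \emph{layer} is an interval $[j\tau,(j+1)\tau]\subset[1,n-1]$ with $j$ an integer. Its \emph{sites} are the points
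\[ z=\big((j+\tfrac12)\tau,\ \omega_{q,j}\big), \]
one for each $w$-square $q$. Because consecutive layers use different discs, the balls $B(z,4\tau)$ around all the sites are disjoint.

A \emph{crossing} at a site $z$ is a piece of a path that runs from a hit of $\overline B(z,2\tau)$ to the next exit from $B(z,4\tau)$. Successive crossings are defined by the usual alternating stopping times. Let $\G$ be the $\sigma$-algebra generated by the pieces of the paths that remain when all crossings are cut out. It contains the endpoints of the crossings. Given $\G$, the crossings are independent, and each is a path conditioned on its exit point.

This conditioning is the transform by a positive harmonic function on $B(z,4\tau)$. So Lemma \ref{local} shows that, given $\G$,
\begin{itemize}
\item[(i)] two crossings at the same site meet with probability at least $p_0>0$;
\item[(ii)] the time that a crossing spends in $B(z,\tau)$ has mean at most $C\tau^2$.
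\end{itemize}
By (ii) and Jensen's inequality, we can fix $b>0$ such that this time $S$ satisfies
\begin{equation}\label{bdef}
\E\big[\exp(-\tfrac12 b\tau^{-2}S)\mid\G\big]\ge(1-p_0)^{1/2}.
\end{equation}

Let $\chi$ be an assignment of a colour to each site. Let $V_i^\chi$ equal $b\tau^{-2}$ on the balls $B(z,\tau)$ with $\chi(z)\ne i$, and $0$ elsewhere. For a single path $X$ started uniformly at level $0$, put
\[ Z(V)=\E\exp\Big(-\frac12\int_0^{T_n}V(X_s)\,ds\Big). \]

\begin{lemma}[Colouring lemma]\label{colour}
$\displaystyle \Prob(A_n)\le\sum_\chi\prod_{i=1}^m Z(V_i^\chi)^{k_i}$.
\end{lemma}

\begin{proof}
Let $\chi^*(z)$ be a colour with the most crossings at $z$, with ties broken by a fixed rule. Let $N_z$ be the number of crossings at $z$ of all the other colours. These quantities are $\G$-measurable.

At $z$ we can form at least $N_z/2$ disjoint pairs of crossings, each containing two different colours. Indeed, if there are $N$ crossings in all, the largest number of such pairs is $\min(\lfloor N/2\rfloor,N_z)$, and $N_z\le N-1$ when $N\geq 1$. By (i), conditional independence and \eqref{bdef},
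\[ \Prob(A_n\mid\G)\le\prod_z(1-p_0)^{N_z/2}
\le\E\Big[\prod_X\exp\Big(-\frac12\int_0^{T_n}V_{i(X)}^{\chi^*}(X_s)\,ds\Big)\ \Big|\ \G\Big]. \]
Here the last product is over all paths, and $i(X)$ is the colour of $X$. Bound the term for $\chi^*$ by the sum of the same terms over all deterministic $\chi$. Then take expectations and use the independence of the paths.
\end{proof}

\subsection{A sum over colourings of the sphere}

The next lemma is a version of the differential inequality of Carleman (1933).

\begin{lemma}\label{carleman}
Suppose $V\ge0$ is bounded and vanishes at levels outside $[\frac12,n-\frac12]$. Then, with an absolute constant $C$,
\[ Z(V)\le C\exp\Big(-\int_0^n\alpha(V(t,\cdot))\,dt\Big). \]
\end{lemma}

\begin{proof}
Let $u(x)$ be the expectation defining $Z(V)$, for a path started at $x$. Then $0<u\le1$, $\LL u=Vu$ below level $n$, and $u=1$ at level $n$. Put $H(t)=(\int_{S^2}u(t,\cdot)^2)^{1/2}$. Since $u^2$ is subharmonic in the Euclidean ball, $H'\ge0$. The Cauchy--Schwarz inequality gives $(H')^2\le\int u_t^2$. Hence, for almost every $t$,
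\[ H(H''+H')\ge\int_{S^2}u\,(u_{tt}+u_t)=\int_{S^2}\big(|\nabla_\omega u|^2+Vu^2\big)\ge\lambda(V(t,\cdot))\,H^2. \]

Set $y=H'/H+\frac12$ and $\mu=\alpha(V(t,\cdot))+\frac12$. The inequality says that $y'\ge\mu^2-y^2$, and so
\[ (\log y)'\ge\mu^2/y-y\ge2\mu-2y. \]
We have $y(0)\ge\frac12$. Also $y(n)\le C$, because $u$ is harmonic and bounded by $1$ between levels $n-\frac12$ and $n$, with constant boundary values at level $n$. Integrating,
\[ \log\frac{H(n)}{H(0)}=\int_0^n(y-\tfrac12)\,dt\ge\int_0^n\alpha(V(t,\cdot))\,dt-C. \]
Finally, $Z(V)\le H(0)/\sqrt{4\pi}=H(0)/H(n)$.
\end{proof}

From now on, a \emph{colouring} $\chi$ is a map from the $w$-squares to $\{1,\dots,m\}$. For a residue $j$ modulo $10$, which we suppress from the notation, let $U_i^\chi$ equal $b\tau^{-2}$ on the discs $D(\omega_{q,j},\tau/2)$ with $\chi(q)\ne i$, and $0$ elsewhere on $S^2$. Define
\[ \Sigma=\max_j\ \sum_\chi\exp\Big(-\tau\sum_{i=1}^m k_i\,\alpha(U_i^\chi)\Big). \]

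\begin{proposition}\label{reduction}
For every scale $w$, $\ \xi(k_1,\dots,k_m)\ge-\tau^{-1}\log\Sigma$.
\end{proposition}

\begin{proof}
An assignment of colours to the sites amounts to one colouring for each layer. At every level in a layer, the ball $B(z,\tau)$ around one of its sites contains the corresponding disc of radius $\tau/2$. Thus, at those levels, $V_i^\chi(t,\cdot)$ dominates the potential $U_i$ of that layer's colouring.

Insert Lemma \ref{carleman} into Lemma \ref{colour}. The sum then factorizes over the layers, and
\[ \Prob(A_n)\le C^{k_1+\dots+k_m}\,\Sigma^{N}, \]
where $N\sim n/\tau$ is the number of layers. Let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{twosec}

The sum $\Sigma$ has $2^{6/w^2}$ terms when $m=2$. Bounding it by this number times its largest term would give an error of order $kw+w^{-3}$, which is at best $k^{3/4}$. To reach $k^{2/3}$ we show that a complicated colouring has a larger exponent, and then count as in the argument of Peierls (1936).

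\subsection{Preliminary estimates}

For a dyadic scale $r\ge w$, write $\ell_r=1+\log_2(r/w)$. The following lemma replaces a potential by a hard wall.

\begin{lemma}\label{ground}
There are absolute constants $r_0>0$ and $C<\infty$ with the following property. Let $U=U_i^\chi$ and $\lambda=\lambda(U)$, and let $f>0$ be the principal eigenfunction with $\|f\|_2=1$. For $w\le r\le r_0$, let $E$ be the union of the $r$-squares that contain a $w$-square of colour different from $i$. Then
\begin{equation}\label{mass}
\int_E f\le C\lambda\,r^2\ell_r .
\end{equation}
Moreover, the open set $\Omega=\{f>r\}$ satisfies
\begin{equation}\label{trunc}
|\Omega|\le|S^2\setminus E|+C\lambda\,r\ell_r,\qquad\lambda(\Omega)\le(1+Cr)\,\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the measure with density $Uf$. Since $\Delta f=Uf-\lambda f$, its total mass is $\lambda\int f\le\sqrt{4\pi}\,\lambda$.

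Take an $r$-square $Q\subset E$. It contains a disc $D_0=D(x,\tau/2)$ on which $U=b\tau^{-2}$. We have $Q\subset D:=D(x,\rho)$ with $\rho=Cr$, and $\rho\le\pi/2$ if $r_0$ is small. Let $\bar f(s)$ be the mean of $f$ on the circle of radius $s$ around $x$. Since $\int_{D_0}f=b^{-1}\tau^2\mu(D_0)$, there is $s_0\in[\tau/4,\tau/2]$ with $\bar f(s_0)\le C\mu(D)$. For $s\le\rho$, the divergence theorem gives
\[ 2\pi\sin s\;\bar f'(s)=\int_{D(x,s)}\Delta f\le\mu(D). \]
Therefore $\bar f(s)\le C\ell_r\,\mu(D)$ for $s_0\le s\le\rho$. Adding the contribution of $D_0$, we obtain
\[ \int_Qf\le Cr^2\ell_r\,\mu(D). \]
The discs $D$ for different squares $Q$ have bounded overlap, so summing proves \eqref{mass}.

The first bound in \eqref{trunc} follows from \eqref{mass} and Markov's inequality. For the second, test the equation for $f$ against $g=(f-r)_+$. This gives
\[ \int|\nabla g|^2\le\lambda\int fg\le\lambda\|g\|_2 . \]
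Since $g\in H^1_0(\Omega)$ and $\|g\|_2\ge1-\sqrt{4\pi}\,r$, we get $\lambda(\Omega)\le\lambda/\|g\|_2\le(1+Cr)\lambda$.
\end{proof}

For the rest of this section, $m=2$, $1/R\le l/k\le R$, and constants may depend on $R$. We abbreviate $\Lambda=\Lambda(k,l)$, and note that $\Lambda\le k+l\le Ck$.

Call an $r$-square \emph{mixed} if it contains $w$-squares of both colours. Let $M_r(\chi)$ be the number of mixed $r$-squares, and put
\[ M(\chi)=\sum_{w\le r\le1}M_r(\chi),\qquad \mathcal E(\chi)=k\,\alpha(U_1^\chi)+l\,\alpha(U_2^\chi). \]

\begin{proposition}\label{energy}
There exist $c_1>0$ and $C<\infty$ such that, for every scale $w$ and every colouring $\chi$,
\[ \mathcal E(\chi)\ge\Lambda-Ckw+c_1kw^2M(\chi). \]
\end{proposition}

\begin{proof}
We claim that for each dyadic $r\in[w,1]$,
\begin{equation}\label{onescale}
\mathcal E(\chi)\ge\Lambda+k\,(c\,r^2M_r-C\,r\ell_r).
\end{equation}
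Granting this, average \eqref{onescale} over $r$ with weights proportional to $(w/r)^2$. These numbers have sum between $1$ and $4/3$. Also
\[ \sum_r(w/r)^2r^2M_r=w^2M,\qquad\sum_r(w/r)^2r\ell_r=w\sum_r(w/r)\ell_r\le Cw, \]
and the proposition follows.

To prove \eqref{onescale}, note that $r^2M_r\le6$. Taking $c\le1/6$, we may assume that $\mathcal E(\chi)\le\Lambda+k$. Then both $\lambda(U_i^\chi)$ are bounded by a constant. Taking $C$ large, we may also assume that $r\ell_r$ is less than any prescribed constant, since otherwise the right side of \eqref{onescale} is negative.

Apply Lemma \ref{ground} to both colours. We obtain open sets $\Omega_1,\Omega_2$, with areas $s_1,s_2$. For colour $i$, the set $S^2\setminus E$ is the union of the $r$-squares that are entirely of colour $i$. Let $v\asymp r^2M_r$ be the total area of the mixed $r$-squares. Then \eqref{trunc} and Lemma \ref{FH} give
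\begin{equation}\label{areas}
s_1+s_2\le4\pi-v+Cr\ell_r,\qquad\bar\alpha(s_i)\le\alpha(\Omega_i)\le\alpha(U_i^\chi)+Cr .
\end{equation}

The second inequality forces $s_1,s_2\ge s_*$ for a constant $s_*>0$. Since $r\ell_r$ is small, the first then gives $s_1,s_2\le4\pi-s_*/2$. So both $s_1$ and $4\pi-s_2$ lie in $[s_*/2,\,4\pi-s_*/2]$. On this interval $-C\le\bar\alpha'\le-c$, by Lemma \ref{caps}. The first inequality in \eqref{areas} therefore implies
\[ \bar\alpha(s_1)\ge\bar\alpha(4\pi-s_2)+cv-Cr\ell_r . \]
Caps of areas $4\pi-s_2$ and $s_2$ are complementary, so $k\bar\alpha(4\pi-s_2)+l\bar\alpha(s_2)\ge\Lambda$. Combining this with the last display and the second inequality in \eqref{areas} proves \eqref{onescale}.
\end{proof}

\subsection{Lower bound}

We encode a colouring as follows. Label each of the six $1$-squares as red, blue or mixed. Then, in a fixed order, label the four children of each mixed square in the same way. The resulting word determines $\chi$ and has length $6+4M(\chi)$. So at most $3^{6+4M}$ colourings have $M(\chi)=M$. Since $\tau=\epsilon_0w$, Proposition \ref{energy} gives
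\[ \Sigma\le e^{-\tau\Lambda+C\tau kw}\sum_{M\ge0}3^{6+4M}\exp(-c_1\epsilon_0kw^3M). \]

For $k$ larger than a constant, we can choose a dyadic $w\le1$ with $6\le c_1\epsilon_0kw^3<48$. Then $w\asymp k^{-1/3}$, and the series is at most $2\cdot3^6$ because $81e^{-6}<1/2$. By Proposition \ref{reduction},
\[ \xi(k,l)\ge\Lambda-Ckw-C/w\ge\Lambda-Ck^{2/3}. \]
For bounded $k$, the same inequality holds after increasing $C$, since $\xi\ge0$.

\subsection{Upper bound}

Let $\theta$ attain the minimum that defines $\Lambda(k,l)$. Both $\alpha_\theta$ and $\alpha_{\pi-\theta}$ are at most $1+R$. So $\theta$ lies in a compact subset of $(0,\pi)$ that depends only on $R$.

Let $0<\delta\le\delta_0$, where $\delta_0$ is a small constant. Let $\Omega_1$ be the cap of radius $\theta+\delta$ around the north pole, and $\Omega_2$ the cap of radius $\pi-\theta+\delta$ around the south pole. They overlap in a band of width $2\delta$. Writing $\beta_i=\alpha(\Omega_i)$, Lemma \ref{caps} gives
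\begin{equation}\label{gain}
k\beta_1+l\beta_2\le\Lambda-ck\delta .
\end{equation}

Let $\varphi_i$ be the positive principal eigenfunction of $\Omega_i$, normalized in $L^2$. Let $\widehat\Prob_i$ be the law of the $h$-process for $h_i=e^{\beta_it}\varphi_i$. Under this law the level is a Brownian motion with drift $\beta_i+\frac12$. The direction is an independent diffusion in $\Omega_i$, with generator $\frac12\Delta+\nabla\log\varphi_i\cdot\nabla$ and stationary density $\varphi_i^2$. Since the radii of the caps vary in a compact set, $\varphi_i$ is uniformly comparable to the distance from $\partial\Omega_i$, and $|\nabla\varphi_i|\le C$.

Let $S_1\subset S_1'$ be the caps of radii $\theta/3$ and $2\theta/3$ around the north pole. Define $S_2\subset S_2'$ around the south pole in the same way, using $\pi-\theta$. For small $\delta_0$, these caps stay a fixed distance from the band.

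\begin{lemma}\label{pair}
Let $X^1,X^2$ be independent, with laws $\widehat\Prob_1,\widehat\Prob_2$, started at level $0$ with directions in $S_1,S_2$. The probability that they are disjoint when stopped at level $n$ is at least $c\exp(-C\delta^4n)$.
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $\delta$ whose centre has direction in the band. We first show that
\begin{equation}\label{hit}
\widehat\Prob_i\{X^i\mbox{ hits }B\}\le C\delta^3 .
\end{equation}

Let $B^*$ be the concentric ball of radius $K\delta$. If the constant $K$ is large, then from any point of $B$ in its cone the process stays in $B^*$ for time $\delta^2$ with probability at least $1/2$. To see this, note that near the band the level and the longitude have bounded coefficients. The distance $d$ from the direction to $\partial\Omega_i$ has drift $O(1/d)$, so $d^2$ has bounded drift. The maximal inequality now gives the claim.

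Suppose for the moment that the initial direction has density $\varphi_i^2$. The level spends expected time $O(\delta)$ in any interval of length $2K\delta$. The direction is stationary and independent of the level, and $\varphi_i\le C\delta$ on $B^*$. So the expected total time spent in $B^*$ is at most $C\delta\cdot\delta^2\cdot\delta^2$. Dividing by $\delta^2/2$ gives \eqref{hit} for this initial law. The function
\[ x\mapsto h_i(x)\,\widehat\Prob_i^x\{X^i\mbox{ hits }B\} \]
is harmonic in $\R\times S_i'$. The Harnack inequality therefore extends \eqref{hit} to every starting point in $\{0\}\times S_i$.

Let $L\ge3$. The two paths can meet only in the band, and the part of the band between levels $-1$ and $L$ is covered by $CL\delta^{-2}$ balls of radius $\delta$. By \eqref{hit} and independence,
\begin{equation}\label{meet}
\Prob\{X^1,X^2\mbox{ meet between levels $-1$ and }L\}\le C_2L\delta^4 .
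\end{equation}

Call the path $X^i[0,T_L]$ \emph{tidy} if the following conditions hold:
\begin{itemize}
\item it stays above level $-1$;
\item its direction is in $S_i'$ whenever its level is in $[-1,1]\cup[L-1,L]$;
\item its final direction is in $S_i$.
\end{itemize}
The probability of being tidy is at least a constant $c_2>0$, independent of $L$, $\delta$ and the starting direction in $S_i$. Indeed, with probability at least $c$ the level stays above $-1$, exceeds $1$ at all times after $1$, and satisfies $T_{L-1}\ge2$ and $T_L\le T_{L-1}+1$. Condition on such a level process. With probability at least $c$, the direction stays in $S_i'$ during $[0,1]$. Given this, its law at any fixed time $s\geq2$ gives mass at least $c$ to the concentric cap of half the radius of $S_i$. So with a further probability at least $c$, it stays in $S_i$ during $[T_{L-1},T_{L-1}+1]$.

Take $L=\lfloor c_2^2/(2C_2\delta^4)\rfloor$, which is at least $3$ if $\delta_0$ is small. By \eqref{meet}, with probability at least $c_2^2/2$ the paths up to level $L$ are both tidy and are disjoint.

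Now repeat this between the hitting times of levels $L,2L,\dots$, using the strong Markov property. Tidy pieces from different stages can share a level only if the stages are consecutive and the level is within $1$ of their junction. At such a level their directions lie in $S_1'$ and $S_2'$, so they cannot meet. The probability in the lemma is therefore at least $(c_2^2/2)^{\lceil n/L\rceil}$.
\end{proof}

Take $k$ independent paths with law $\widehat\Prob_1$ and $l$ with law $\widehat\Prob_2$, with initial directions uniform on $S_1$ and $S_2$. Let $\hat p_n(k,l)$ be the probability that the two colours are disjoint up to level $n$. Given the red paths, the blue paths are independent and identically distributed. So Jensen's inequality gives $\hat p_n(k,l)\ge\hat p_n(k,1)^l$. In the same way $\hat p_n(k,1)\ge\hat p_n(1,1)^k$. By \eqref{htrans} and Lemma \ref{pair},
\[ \Prob(A_n)\ge c^{k+l}e^{-(k\beta_1+l\beta_2)n}\,\big(ce^{-C\delta^4n}\big)^{kl}. \]
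Let $n\to\infty$ and use \eqref{gain}. We obtain
\[ \xi(k,l)\le\Lambda-ck\delta+Ck^2\delta^4 . \]
Choosing $\delta=\epsilon k^{-1/3}$, with $\epsilon$ a small constant, completes the proof of Theorem \ref{main1}. \qed

\section{Many packets}\label{manysec}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
The upper bound follows from \eqref{cones}. For the lower bound, fix $w$ and let
\[ \Lambda_w=\min_{j,\chi}\sum_i a_i\,\alpha(U_i^\chi). \]
There are $m^{6/w^2}$ colourings, so Proposition \ref{reduction} gives
\[ \xi(\lceil a_1k\rceil,\dots,\lceil a_mk\rceil)\ge k\Lambda_w-Cw^{-3}\log m . \]
It is therefore enough to show that $\liminf_{w\to0}\Lambda_w\ge\Lambda(a_1,\dots,a_m)$.

Take a sequence $w\to0$ along which $\Lambda_w$ converges to a finite limit. Let $f_i^w$ be the normalized principal eigenfunctions for a minimizing colouring. They are bounded in $H^1(S^2)$. Along a subsequence, they converge in $L^2$ and weakly in $H^1$ to functions $f_i\ge0$ with $\|f_i\|_2=1$. We may also assume that the eigenvalues converge, and then
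\[ \int|\nabla f_i|^2\le\lim\lambda(U_i^\chi). \]
If $i\ne i'$, the colour of every $w$-square differs from at least one of $i,i'$. So \eqref{mass} with $r=w$ gives $\int\min(f_i^w,f_{i'}^w)=O(w^2)$. Hence $f_if_{i'}=0$ almost everywhere.

Approximate each $f_i$ in $H^1$ by a smooth function $g_i\ge0$, and put
\[ \tilde g_i=\Big(g_i-\sum_{i'\ne i}g_{i'}\Big)_+ . \]
The open sets $\Omega_i=\{\tilde g_i>0\}$ are disjoint. Taking positive parts is continuous in $H^1$, so $\tilde g_i\to f_i$ in $H^1$ as the approximation improves. Thus $\limsup\lambda(\Omega_i)\le\int|\nabla f_i|^2$, which gives $\Lambda(a_1,\dots,a_m)\le\lim\Lambda_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
The sphere contains $m$ disjoint caps of radius $cm^{-1/2}$. The upper bound follows from \eqref{cones} and Lemma \ref{caps}.

For the lower bound, divide the paths into $k$ independent groups, each with one path of every colour. This gives $\xi(k,\dots,k)\ge k\,\xi(1,\dots,1)$, so we may take $k=1$. Since $\xi(1,\dots,1)\ge\xi(1,1)>0$, we may also assume that $m$ is large.

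Use the sites of Section \ref{redsec}, and consider every tenth layer. There are $N\asymp n/w$ such layers. When a path first reaches the middle level of one of them, it is within distance $C\tau$ of a site $z$ of that layer. With conditional probability at least an absolute constant $c_3$, it visits $\overline B(z,2\tau)$ before its level changes by $5\tau$. In that case it has a crossing at $z$.

Let $Y$ be the number of pairs consisting of a path and a site at which that path has a crossing. Then $Y$ is $\G$-measurable and dominates a binomial variable with parameters $mN$ and $c_3$. Hence
\[ \Prob\{Y\le c_3mN/2\}\le e^{-cmN}. \]
The total number of sites is at most $CNw^{-2}$. Choose $w\asymp m^{-1/2}$ so that this is at most $c_3mN/4$.

A site crossed by $y$ different paths provides at least $(y-1)/2$ disjoint pairs of crossings of different colours. So if $Y>c_3mN/2$, there are at least $c_3mN/8$ such pairs in all. By property (i) of crossings,
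\[ \Prob(A_n)\le e^{-cmN}+(1-p_0)^{c_3mN/8}. \]
Therefore $\xi(1,\dots,1)\ge cm/w\ge cm^{3/2}$.
\end{proof}

\section{Antipodal starting points}\label{refsec}

In this section we use Euclidean coordinates and ordinary time. The idea is to fold the paths along a plane and treat the forgotten signs as Ising spins, as in the cluster algorithm of Wolff (1989). The positivity that we then use is the first inequality of Griffiths (1967).

\begin{proof}[Proof of Theorem \ref{main3}]
Let $x_1,x_2,x_2'$ be points of the unit sphere with $|x_1-x_2|<|x_1-x_2'|$. By rotation invariance, it suffices to prove that $q_n(x_1,x_2)\le q_n(x_1,x_2')$. The plane that bisects $x_2$ and $x_2'$ passes through the origin. We take it to be horizontal, with $x_1$ and $x_2$ strictly above it.

Fix $\eta,\epsilon>0$. Sample each of the two Brownian motions at times $0,\eta,2\eta,\dots$, up to its first sample of norm at least $e^n$. Let $G$ be the event that every sample of the first motion is at distance more than $\epsilon$ from every sample of the second.

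Fold the samples by replacing each height with its absolute value. The number of samples is determined by the folded sequences. The law of these sequences is the same whether the second motion starts at $x_2$ or at $x_2'$. We condition on them.

Let $\sigma_i$ be the sign of the height of the $i$th sample of the first motion. Let $\sigma_j'$ be \emph{minus} the sign of the height of the $j$th sample of the second. The two sequences of signs are conditionally independent Markov chains. If two consecutive folded heights are $y$ and $y'$, the Gaussian density shows that the transition probability from a sign $\sigma$ to the next sign $\tilde\sigma$ is
\[ \tfrac12\big(1+\sigma\tilde\sigma\tanh(yy'/\eta)\big). \]

Two points with given folded positions are at least as far apart on opposite sides of the plane as on the same side. So the indicator that samples $i$ and $j$ are more than $\epsilon$ apart is one of
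\[ 0,\qquad 1,\qquad\tfrac12(1+\sigma_i\sigma_j'). \]
The conditional probability of $G$ is obtained by multiplying all these factors and summing over all signs except $\sigma_0$ and $\sigma_0'$. The product is a polynomial in the signs with nonnegative coefficients, and each monomial has even degree. After summation, each monomial is a nonnegative multiple of $1$ or of $\sigma_0\sigma_0'$. The conditional probability thus has the form $A+B\sigma_0\sigma_0'$, where $A,B\ge0$ depend only on the folded sequences.

Starting the second motion at $x_2$ gives $A-B$, and starting it at $x_2'$ gives $A+B$. So $\Prob(G)$ is at least as large for $x_2'$ as for $x_2$.

As $\eta\to0$, the sampled sets converge almost surely in the Hausdorff metric to the traces of the stopped motions. For all but countably many $\epsilon$, the inequality therefore passes to the event that these traces are more than $\epsilon$ apart. The traces are compact, so letting $\epsilon\to0$ completes the proof.
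\end{proof}

\section{Future directions}\label{futsec}

We expect that $(2k-\xi(k,k))/k^{2/3}$ converges. Its limit should be the free energy of a flat interface between the two colours. Proving this would require control of the interface at distances of order $k^{-1/3}$, whereas Proposition \ref{energy} controls only its size. The same control should lead to a description of the invariant measure for large packets. We have also not treated unbounded ratios $l/k$.

For $m\ge3$ we have found only the leading term. The proof of Proposition \ref{energy} compares two sets with complementary caps, and this comparison has no counterpart for three sets. Three equal lunes show that $\Lambda(1,1,1)\le9/2$, and Bishop (1992) conjectured that this partition is optimal. By Theorem \ref{main2}(a), the equality $\Lambda(1,1,1)=9/2$ is equivalent to $\xi(k,k,k)\sim9k/2$.

\begin{thebibliography}{99}

\bibitem{Bi} C.~J. Bishop (1992). Some questions concerning harmonic measure. In \emph{Partial Differential Equations with Minimal Smoothness and Applications}, IMA Vol. Math. Appl. 42, 89--97. Springer.

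\bibitem{BL} K. Burdzy and G.~F. Lawler (1990). Nonintersection exponents for Brownian paths. I. Existence and an invariance principle. \emph{Probab. Theory Related Fields} \textbf{84}, 393--410.

\bibitem{Ca} T. Carleman (1933). Sur une in\'egalit\'e diff\'erentielle dans la th\'eorie des fonctions analytiques. \emph{C. R. Acad. Sci. Paris} \textbf{196}, 995--997.

\bibitem{DC} M. Daoud and J.~P. Cotton (1982). Star shaped polymers: a model for the conformation and its concentration dependence. \emph{J. Physique} \textbf{43}, 531--538.

\bibitem{FH} S. Friedland and W.~K. Hayman (1976). Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions. \emph{Comment. Math. Helv.} \textbf{51}, 133--161.

\bibitem{Gao} Y. Gao, X. Li, Y. Li, R. Liu and X. Liu (2024). A boundary Harnack principle and its application to analyticity of 3D Brownian intersection exponents. arXiv:2411.14921.

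\bibitem{Gr} R.~B. Griffiths (1967). Correlations in Ising ferromagnets. I. \emph{J. Math. Phys.} \textbf{8}, 478--483.

\bibitem{L89} G.~F. Lawler (1989). Intersections of random walks with random sets. \emph{Israel J. Math.} \textbf{65}, 113--132.

\bibitem{L96} G.~F. Lawler (1996). Hausdorff dimension of cut points for Brownian motion. \emph{Electron. J. Probab.} \textbf{1}, no. 2.

\bibitem{L98} G.~F. Lawler (1998). Strict concavity of the intersection exponent for Brownian motion in two and three dimensions. \emph{Math. Phys. Electron. J.} \textbf{4}, Paper 5.

\bibitem{LSW1} G.~F. Lawler, O. Schramm and W. Werner (2001). Values of Brownian intersection exponents. II. Plane exponents. \emph{Acta Math.} \textbf{187}, 275--308.

\bibitem{LSW2} G.~F. Lawler, O. Schramm and W. Werner (2002). Values of Brownian intersection exponents. III. Two-sided exponents. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{38}, 109--123.

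\bibitem{LV} G.~F. Lawler and B. Vermesi (2012). Fast convergence to an invariant measure for non-intersecting 3-dimensional Brownian paths. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} \textbf{9}. arXiv:1008.4830.

\bibitem{Liu} R. Liu (2026). An explicit lower bound for the growth exponent of three-dimensional loop-erased random walk. arXiv:2609.18643.

\bibitem{Pe} R. Peierls (1936). On Ising's model of ferromagnetism. \emph{Proc. Cambridge Philos. Soc.} \textbf{32}, 477--481.

\bibitem{Shi} Q. Shi, R. Liu, X. Li, M. Li and Y. Deng (2026). Intersection exponents of simple random walks in two and three dimensions. arXiv:2609.25968.

\bibitem{Sp} E. Sperner, Jr. (1973). Zur Symmetrisierung von Funktionen auf Sph\"aren. \emph{Math. Z.} \textbf{134}, 317--327.

\bibitem{We} W. Werner (1997). Asymptotic behaviour of disconnection and non-intersection exponents. \emph{Probab. Theory Related Fields} \textbf{108}, 131--152.

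\bibitem{Wo} U. Wolff (1989). Collective Monte Carlo updating for spin systems. \emph{Phys. Rev. Lett.} \textbf{62}, 361--364.

\end{thebibliography}

\end{document}
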